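# Galois Groups of Zeros of Homogeneous Vector Bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a generic section of a spanned, completely reducible homogeneous bundle on a flag variety has finitely many zeros. We prove that their Galois group is a tower of simply laced Weyl groups acting on minuscule weights. Its index in the group of all permutations that preserve the relative positions of pairs of zeros is a power of two.

## §0. Introduction

Fix a flag variety $X=G/P$ of a connected reductive group over $\mathbb C$. Let $E$ be a spanned $G$-equivariant vector bundle on $X$ which is a direct sum of irreducible bundles. Put
$$V=H^0(X,E),\qquad I=\{(s,x)\in V\times X\mid s(x)=0\},$$
and let $\pi:I\to V$ be the projection. We assume throughout that the zero set $\Omega$ of a generic section is finite and non-empty. The monodromy group $\Gamma$ of $\pi$ is then a transitive permutation group on $\Omega$. It is also the Galois group of the normal closure of $\mathbb C(I)/\mathbb C(V)$.

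Tevelev [Te1], [Te2] stratified the isotropy representation $\mathfrak g/\mathfrak p$ in order to decide whether a generic section has zeros. We take up the next question: what structure do these zeros carry, that is, which groups $\Gamma$ occur? The examples include linear spaces on complete intersections, isotropic subspaces of tensors, Schubert problems on Grassmannians, and subrepresentations of generic representations of quivers without loops.

A *minuscule group* is the Weyl group of an irreducible simply laced root system, acting on the orbit of a minuscule weight. The list is:

- $S_n$ acting on $k$-element subsets;
- $W(D_n)$ acting on $2n$ or on $2^{n-1}$ points;
- $W(E_6)$ acting on 27 points and $W(E_7)$ acting on 56 points.

Our main result holds for all $G$, $P$ and $E$ as above.

**Theorem 1.** *The map from $\Omega$ to a point is a composition of surjections of $\Gamma$-sets such that, at each step, the stabilizer of a fibre induces a minuscule group on this fibre. In particular, $\Gamma$ embeds in an iterated wreath product of minuscule groups. Conversely, every such wreath product is equal to $\Gamma$ for some $(G,P,E)$.*

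**Corollary.** *If $|\Omega|>1$ and $\Gamma$ is primitive, then $\Gamma$ is $S_n$ on $k$-element subsets, $W(D_n)$ on $2^{n-1}$ points with $n$ odd, or $W(E_6)$ on 27 points. If $\Gamma$ is doubly transitive, then it is the full symmetric group of $\Omega$.*

The *relative position* of two points of $X$ is their $G$-orbit in $X\times X$. Let $\widehat\Gamma$ be the group of all permutations of $\Omega$ that preserve the relative position of every pair.

**Theorem 2.** *$\Gamma$ is a subgroup of $\widehat\Gamma$, and its index is a power of two.*

The index can be larger than 1 (see 5.1), and we do not compute it in general.

For the problems that motivated [Te2] we get an explicit answer. Let $\mathcal S$ be the tautological bundle on $\mathrm{Gr}(k,n)$.

**Theorem 3.** *Let $E$ be a direct sum of bundles $S_\lambda\mathcal S^*$, where each $\lambda$ has at most $k$ rows and $|\lambda|\ge2$. Then $\Gamma$ is the full symmetric group, except possibly when*

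1. *$k=2$, $n=4$ and $E=S^3\mathcal S^*$;*
2. *$E$ has exactly two summands, both with $|\lambda|=2$;*
3. *$n=2k$ and $S^2\mathcal S^*$ is a summand of $E$.*

*For a single tensor of any symmetry type, the 27 lines are the only exception. For complete intersections, the only other exceptions are intersections of two quadrics.*

Earlier work treats particular families. Harris [Ha] found the Galois groups of lines on hypersurfaces. Hashimoto and Kadets [HK] showed that, outside the two exceptions above, the group of linear spaces on a complete intersection contains the alternating group. Their proof uses the classification of finite simple groups and leaves open whether the group is symmetric. Yahl [Ya] verified this by computer for $|\Omega|<75000$.

For Schubert problems, Vakil [Va] gave a criterion for containing the alternating group and described Derksen's examples of $S_n$ acting on subsets. Sottile and White [SW] proved double transitivity for special Schubert problems and for all problems on $\mathrm{Gr}(2,n)$ and $\mathrm{Gr}(3,n)$. By the Corollary, these groups are symmetric. See [SY] for a survey.

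Complete reducibility is needed. The nine flexes of a plane cubic are the zeros of a spanned homogeneous bundle on the variety of flags in $\mathbb P^2$, and their Galois group $\mathrm{ASL}_2(\mathbb F_3)$ is doubly transitive [Ha].

The proofs of Theorems 1 and 2 involve no case analysis. In §1 we describe the kernels of the maps whose ranks were studied in [Te1]. In §2 we attach a root system to each branch divisor of $\pi$. Two ideas used there are known: the study of branch divisors through projective duality, as in [Es], and the fact that vanishing cycles with finite monodromy form a root system [De, §4.4]. The main difficulty lies in the divisors contracted by $\pi$, which are treated in §3. The tower is built in §4, and §5 contains the examples and Theorem 3.

We write $N=\dim V=\dim I$. When finitely many varieties map to an irreducible variety $\Sigma$, a *generic* point of $\Sigma$ is chosen so that all fibres have their generic dimension and generic smoothness applies.

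## §1. Faces

Write $E=\bigoplus E_i$ with $E_i$ irreducible, and put $U=V^*=\bigoplus U_i$. Each $U_i=H^0(X,E_i)^*$ is irreducible by the Borel–Weil theorem. For a cocharacter $\theta$ of $G$, let $U_i^\theta$ be the eigenspace of $\theta$ in $U_i$ of largest weight. It is the space of invariants of the unipotent radical of the parabolic subgroup defined by $\theta$, so it depends only on that subgroup.

**Definition.** A *face* is a subspace $\bigoplus_{i\in J}U_i^\theta\subset U$, where $\theta$ is any cocharacter and $J$ is any set of indices.

For example, $U$ and $F_x=E_x^*\subset U$ are faces, and $s(x)=0$ if and only if $s\perp F_x$. Faces have parabolic stabilizers and fall into finitely many $G$-orbits, called *types*. Let $X_\tau$ be the flag variety of faces of type $\tau$.

**Face Lemma.**

(A) *The intersection of two faces is a face.*

(B) *Let $F$ be a face defined by $\theta$, and let $\mathfrak n^-\subset\mathfrak g$ be the sum of the negative weight spaces of $\theta$. For $u\in F$ and $\xi\in\mathfrak n^-$,*
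$$\xi u\in F\iff \xi u=0\iff u\in\exp(\xi)F.$$

*Proof.* (A) Two parabolic subgroups contain a common maximal torus, so we can define both faces by commuting cocharacters $\theta,\theta'$. Then $U_i^\theta\cap U_i^{\theta'}$ is either $0$ or $U_i^{\theta+\theta'}$.

(B) The vectors $\xi u$ and $\exp(-\xi)u-u$ lie in $\mathfrak n^-U$, which meets $F$ trivially. Since $\xi$ is nilpotent, they vanish simultaneously. ∎

Thus every $u\in U$ lies in a unique smallest face $F(u)$. Put $U_\tau=\{u\mid F(u)\in X_\tau\}$.

*Remark.* For irreducible $E$, the transpose of the map $\Psi_V(\xi)$ of [Te1] is $\xi:F_x\to U/F_x$. By (B) its kernel is $F_x\cap\exp(\xi)F_x$. So its rank depends only on the Bruhat cell of $\exp\xi$, whatever $V$ is.

**Lemma 1.**

(A) *Let $F$ be a face with stabilizer $Q$. Then $X_F=\{x\mid F\subset F_x\}$ is empty or a single $Q$-orbit. If $F=F(u)$, then $\xi\in\mathfrak g$ is tangent to $X_F$ at $x$ if and only if $\xi u\in F_x$.*

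(B) *If $U_\tau$ is non-empty, it is a locally closed subvariety of $U$, isomorphic to an open subset of the tautological bundle on $X_\tau$. Its tangent space at $u$ is $F(u)+\mathfrak gu$.*

*Proof.* (A) Let $x\in X_F$. By the Face Lemma, in the chart $\exp(\mathfrak n^-)x$ the set $X_F$ is given by $\xi F=0$. If $F=F(u)$, it is also given by $\xi u=0$, which yields the tangent space. As $\xi F=0$ implies $\exp\xi\in Q$, every $Q$-orbit in $X_F$ is open in $X_F$, hence closed. A parabolic subgroup has only one closed orbit in $X$.

(B) The union of all faces of dimension less than $\dim F$ is closed. Over its complement, the proper map $G\times_QF\to U$ is injective with image $U_\tau$. It is an immersion there. Indeed, if $\xi\in\mathfrak n^-$ and $\xi u\in F=F(u)$, then $\xi$ kills $u$ and therefore preserves $F(u)$. ∎

By (A), the pairs $(F,x)\in X_\tau\times X$ with $F\subset F_x$ form at most one $G$-orbit. Therefore
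$$Y_x=\{F\in X_\tau\mid F\subset F_x\}$$
is empty or a smooth irreducible projective variety. By (B), the conormal bundle of a non-empty $U_\tau$ is
$$\Lambda_\tau=\{(s,u)\in V\times U_\tau\mid s\perp F(u)+\mathfrak gu\}.$$
It is smooth and irreducible of dimension $N$.

**Lemma 2.** *Let $\Sigma\subset V$ be an irreducible subvariety. For all $s$ in a dense open subset of $\Sigma$, the condition $s\perp F(u)+\mathfrak gu$ implies $u\perp T_s\Sigma$.*

*Proof.* On $\Lambda_\tau$ we have $\langle s,u\rangle=0$ and $\langle s,du\rangle=0$, hence $\langle ds,u\rangle=0$. Stratify the preimage of $\Sigma$ in each $\Lambda_\tau$ by smooth varieties and apply generic smoothness. ∎

For $u\in U$, let $f_u(s,x)=\langle s,u\rangle$, and let $C_u\subset I$ be the critical set of $f_u$. The critical set of $\pi$ is the union of the $C_u$ with $u\ne0$.

**Lemma 3.** *We have $C_u=\{(s,x)\mid u\in F_x,\ s\perp F_x+\mathfrak gu\}$. If non-empty, it is smooth and irreducible of codimension $2\operatorname{codim}X_{F(u)}$, and the Hessian of $f_u$ is non-degenerate on its normal bundle.*

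*Proof.* In the chart $(\xi,v)\mapsto\exp(\xi)(v,x)$, where $\xi\in\mathfrak n^-$ and $v\in F_x^\perp$, we have $f_u=\langle v,\exp(-\xi)u\rangle$. This gives the formula for $C_u$. For $x\in X_{F(u)}$, the number $r=\dim\mathfrak n^-u$ equals $\operatorname{codim}X_{F(u)}$. So $C_u$ is a vector bundle over $X_{F(u)}$ and has codimension $2r$. The $(v,v)$-block of the Hessian is zero and the mixed block has rank $r$. Hence the Hessian has rank at least $2r$. ∎

In the same way,
$$\Xi_\tau=\{(s,x,u)\mid u\in U_\tau,\ (s,x)\in C_u\}$$
is empty or smooth and irreducible. It is a vector bundle over an open subset of a vector bundle over the orbit of pairs $F\subset F_x$. It maps to $\Lambda_\tau$.

Each $s\in V$ gives a section of the dual tautological bundle on $X_\tau$, with zero locus
$$Z_\tau(s)=\{F\in X_\tau\mid s\perp F\}.$$
If $s(x)=0$, then $Y_x\subset Z_\tau(s)$. We call $F\in Z_\tau(s)$ *singular* if the section is not transversal there. This means that $s\perp\mathfrak gu$ for some non-zero $u\in F$.

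Fix a dense open $V^\circ\subset V$ over which $\pi$ is étale, no $Z_\tau(s)$ has singular points, and the relative positions of zeros are locally constant. We take $\Omega$ to be the zero set of a base point $s_0\in V^\circ$.

**Lemma 4.** *Two pairs in $\Omega\times\Omega$ lie in the same $\Gamma$-orbit if and only if they have the same relative position. Any two points of $\Omega$ are interchanged by some element of $\Gamma$.*

*Proof.* Monodromy preserves relative positions, and the relative position of $(x,y)$ determines the type of $F_x\cap F_y$. By Lemma 1, the triples $(F,x,y)$ with $F\in X_\tau$ and $x,y\in X_F$ form an irreducible variety. The condition $F=F_x\cap F_y$ is open in it. Over this open set, the sections vanishing at $x$ and $y$ form a vector bundle, which is irreducible. So $\Gamma$ is transitive on the pairs for which $F_x\cap F_y$ has type $\tau$. This condition is symmetric in $x$ and $y$. ∎

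## §2. Walls and Root Systems

A *wall* is an irreducible hypersurface $D\subset V$ consisting of critical values of $\pi$. Small loops around $D$ define a conjugacy class $\mathcal M\subset\Gamma$.

Let $s\in D$ be generic, and let $u$ span the conormal line of $D$ at $s$. The fibre $\pi^{-1}(s)$ is finite, since $\dim\pi^{-1}(D)<N$. By Lemma 2, its critical points lie in $C_u$. The type $\tau$ of $F(u)$ is called the *type of the wall*.

The variety $\Lambda_\tau$ contains an open part of the conormal bundle of $D$, and both have dimension $N$. So $\Lambda_\tau/\mathbb C^*$ maps birationally to $D$, where $\mathbb C^*$ scales $u$. In particular, different walls have different types.

**Proposition 1.** *For every wall $D$ there exist a simply laced root system $\Phi$, possibly reducible, an action of $\Gamma$ on $\Phi$ by automorphisms, and an equivariant map $\omega:\Omega\to\mathbb R\Phi$ with the following properties. Roots are normalized by $(\nu,\nu)=2$.*

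(A) *Each $\sigma\in\mathcal M$ is an involution and acts on $\Phi$ as the reflection in a root $\nu$. All roots arise in this way.*

(B) *For such $\sigma$ and $\nu$, the number $(\omega(x),\nu)$ is $0$ if $\sigma x=x$, and $\pm1$ otherwise.*

(C) *$\Gamma$ is transitive on the pairs $(x,\nu)\in\Omega\times\Phi$ with $(\omega(x),\nu)=1$.*

(D) *Let $D'\ne D$ be a wall whose faces have dimension at least that of the faces of $D$. Then its class $\mathcal M'$ acts trivially on $\Phi$.*

The proof occupies the rest of this section. We keep the notation $s,u,\tau$, and put $F=F(u)$ and $m=\dim Y_x$.

### 2.1. The Node

The map $\Xi_\tau\to\Lambda_\tau$ is dominant and generically finite. Hence $\dim\Xi_\tau=N$, and the map is étale over $(s,u)$. Counting incident pairs gives $\operatorname{codim}X_F=\dim X_\tau-m$. By Lemma 3,
$$N=\dim\Xi_\tau=(\dim X_\tau+\dim F)+N-2(\dim X_\tau-m).$$
Thus $\dim Z_\tau(s_0)=\dim X_\tau-\dim F=2m$. So the $Y_x$, $x\in\Omega$, are cycles of middle dimension in $Z_\tau(s_0)$.

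By Lemma 2, any singular point of $Z_\tau(s)$ contains $u$, so it equals $F$. Trivialize the tautological bundle near $F$ by sections $e_0,\dots,e_r$ with $e_0(F)=u$, and put $q_i=\langle s,e_i\rangle$. At $F$ we have $dq_0=0$, while $dq_1,\dots,dq_r$ are independent, again by Lemma 2.

In the corresponding chart of $\mathbb PU_\tau$, the linear form $s$ becomes $q_0+\sum_{i>0}\lambda_iq_i$. The kernel of its Hessian is the kernel of the differential of $\Lambda_\tau/\mathbb C^*\to V$, which is zero at a generic point. Therefore $q_0$ has a Morse critical point on $\{q_1=\dots=q_r=0\}$.

Take a small generic disc $s_t=s+ts'$ with $\langle s',u\rangle\ne0$. It follows that
$$\mathcal Z=\{(t,F')\mid F'\in Z_\tau(s_t)\}$$
is smooth of dimension $2m+1$. The function $t$ has a single critical point $(0,F)$ on $\mathcal Z$, and this point is non-degenerate. Let $\nu$ be its vanishing cycle, and put $(a,b)=(-1)^m\,a\cdot b$ on middle homology. By the Picard–Lefschetz formula [La], $(\nu,\nu)=2$ and the monodromy around the disc is
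$$a\mapsto a-(a,\nu)\nu.\tag{1}$$

### 2.2. Intersection Numbers

Suppose that $\pi$ is étale at $(s,x)$. Then $F\notin Y_x$ by Lemma 3. The nearby zero of $s_t$ is fixed by the monodromy, and its cycle misses the vanishing sphere.

Now let $(s,x)\in C_u$. The image of $d\pi$ is $u^\perp$, so the preimage of the disc is a smooth curve near $(s,x)$. Parametrize it as $(s_t,x(z))$, where $t=z^e$ and $e\ge2$. Its tangent vector at $z=0$ is $(0,\xi)$ for some non-zero $\xi\in\mathfrak n^-\cong T_xX$.

We claim that $\xi$ is not tangent to $X_F$. Otherwise $\xi u=0$, so $\exp(\mathbb C\xi)$ preserves $C_u$ and $(\xi s,\xi)$ is tangent to $C_u$. We have $\xi s\perp F_x$, because $(0,\xi)$ is tangent to $I$. We also have $\xi s\perp\mathfrak gu$, because $\xi\mathfrak gu\subset\mathfrak gu$. Hence $(\xi s,0)$ is tangent to $C_u$, and so is $(0,\xi)$. This contradicts the fact that $\Xi_\tau\to\Lambda_\tau$ is étale over $(s,u)$.

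Consequently the $(m+1)$-fold $\mathcal Y=\{(z,F')\mid F'\in Y_{x(z)}\}$ embeds in $\mathcal Z$ near $(0,F)$. A non-degenerate quadratic form in $2m+1$ variables has no isotropic subspace of dimension $m+1$. Since $t|_{\mathcal Y}=z^e$, we get $e=2$.

By Witt's theorem there are Morse coordinates in which
$$t=w_0^2+\dots+w_{2m}^2,\qquad T_{(0,F)}\mathcal Y=\{w_{2l-1}=\sqrt{-1}\,w_{2l},\ 1\le l\le m\}.$$
For $t>0$ the vanishing sphere is the set of real points of the fibre. The manifolds $\mathcal Y$ and $\mathbb R^{2m+1}$ meet transversally along a real curve tangent to the $w_0$-axis. On this curve $z^2=t\ge0$, so $z$ is a real coordinate. Therefore each of the two cycles $Y_{x(\pm\sqrt t)}$ meets the sphere transversally in one point.

We have shown that the monodromy $\sigma$ is an involution on $\Omega$. Moreover, $([Y_x],\nu)$ is $0$ if $\sigma x=x$, and $\pm1$ otherwise.

### 2.3. The Root System

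Let $\Phi\subset H_{2m}(Z_\tau(s_0),\mathbb R)$ be the orbit of $\nu$ under $\pi_1(V^\circ)$. By (1) and 2.2, its elements are differences $[Y_x]-[Y_y]$. So $\Phi$ is finite, and the action on it factors through $\Gamma$. It is stable under the reflections (1).

Choose a $\Gamma$-invariant Euclidean product $\{\,,\}$ on $\mathbb R\Phi$. Since (1) is orthogonal for it, $(a,\nu)=2\{a,\nu\}/\{\nu,\nu\}$. All elements of $\Phi$ are conjugate, so $(\,,)$ is a positive multiple of $\{\,,\}$. As $(\,,)$ is integral on $\Phi$, this set is a simply laced root system. Let $\omega(x)$ be the orthogonal projection of $[Y_x]$ to $\mathbb R\Phi$. This proves (A) and (B).

The critical points of $\pi$ over the generic part of $D$ come from the irreducible variety $\Xi_\tau$. Moving the disc along loops in this part of $D$ therefore permutes them transitively, and it preserves $\pm\nu$. Together with $\sigma$, these loops are transitive on the zeros $x$ with $(\omega(x),\nu)\ne0$. This proves (C).

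Finally, let $s'\in D'$ be generic, with conormal vector $u'$. By Lemma 2, a singular point of $Z_\tau(s')$ would contain $F(u')$. This is impossible, because $F(u')$ has a different type and at least the same dimension. So the family $Z_\tau$ is smooth over a neighbourhood of $s'$, which proves (D). ∎

## §3. Contracted Divisors

Let $\Sigma\subset V$ have codimension $j\ge2$ and be the image of a prime divisor of $I$. Let $R$ be the union of all prime divisors with image $\Sigma$. Take a generic $s\in\Sigma$ and put $R_s=R\cap\pi^{-1}(s)$. This set has pure dimension $j-1$.

**Proposition 2.**

(A) *$\pi$ is étale at every point of $\pi^{-1}(s)\setminus R$.*

(B) *Near $R_s$, the divisor $R$ is smooth and the ideal of $\Sigma$ generates the ideal of $R$.*

(C) *The resulting map to the blow-up of $\Sigma$ sends each irreducible component of $R_s$ onto the fibre $\mathbb P^{j-1}$ over $s$.*

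(D) *The image of a small loop around any component of $R$ acts trivially on $\Omega$.*

We argue by induction on $j$. Let $L=(T_s\Sigma)^\perp\subset U$, so $\dim L=j$.

### 3.1. Negativity

Let $R'$ be a prime component of $R$, let $K$ be an irreducible component of $R'_s$, and let $\eta$ be a very ample class on $X$. Then
$$R'\cdot K\cdot\eta^{j-2}<0.\tag{2}$$

Indeed, cut the preimage of a generic affine $j$-plane through $s$ by $j-2$ generic divisors of class $\eta$. We get a smooth surface on which $\pi$ is generically finite. The part of $R'$ over $s$ is a contracted curve on this surface, so its self-intersection is negative [Mu]. The components $K$ are permuted transitively as $s$ moves in $\Sigma$, so (2) holds for each of them.

For $u\in L$, choose a local function $h$ vanishing on $\Sigma$ with $dh(s)=u$. Then $h\circ\pi$ restricts to a section of $\mathcal O(-R')|_K$. This line bundle is non-trivial by (2), so the section has zeros. At these zeros $df_u=d(h\circ\pi)=0$. Hence
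$$C_u\cap K\ne\emptyset\quad\text{and}\quad\dim(C_u\cap K)\ge j-2\qquad\text{for all }u\in L.\tag{3}$$

### 3.2. Critical Sets

**Lemma 5.** *$C_u\subset R$ for every non-zero $u\in L$.*

*Proof.* Let $u\in U_\tau$, and let $R_\tau\subsetneq I$ be the closure of the image of $\Xi_\tau$. Suppose that $R_\tau\not\subset R$. By (3) and the genericity of $s$,
$$\dim(R_\tau\cap R)\ge\dim\Sigma+j-2=N-2.$$
So $R_\tau$ is a prime divisor, and its image strictly contains $\Sigma$.

Let $d$ be the generic fibre dimension of $\Xi_\tau\to R_\tau$. The preimage of $R$ in $\Xi_\tau$ is a proper closed subset, so its dimension is at most $N-2+d$. By (3), its dimension is at least $N-2+\dim(L\cap U_\tau)$. Thus
$$\dim(L\cap U_\tau)\le d.\tag{4}$$

*Case 1: $\Sigma'=\pi(R_\tau)$ has codimension at least 2.* Let $\Lambda'$ be the closure of the image of $\Xi_\tau$ in $\Lambda_\tau$. It is irreducible. Its fibre over $s$ is non-empty and lies in $L\cap U_\tau$ by Lemma 2. By (4), its fibre $A$ over a generic $s'\in\Sigma'$ has dimension at most $d$.

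By induction, (B) and (C) hold for $\Sigma'$. So for a generic point $(s',x')\in R_\tau$, the vectors $u'$ with $(s',x')\in C_{u'}$ form a generic hyperplane in $(T_{s'}\Sigma')^\perp$. Since $0\notin A$, this hyperplane meets $A$ in dimension less than $d$. But the intersection contains the fibre of $\Xi_\tau$ over $(s',x')$, a contradiction.

*Case 2: $\pi(R_\tau)$ is a wall.* By Lemma 2, this wall has type $\tau$ and $d=1$. By (4), $L\cap U_\tau$ lies in finitely many lines.

Put $F=F(u)$. We first check that $F$ is an isolated singular point of $Z_\tau(s)$. A generic vector of $F\cap L$ lies in $U_\tau$, so $F\cap L=\mathbb Cu$. By Lemma 2, any singular point $F'$ contains a line $\mathbb Cu'\subset L$. If $F'$ is close to $F$, this line is close to $\mathbb Cu$. Then $F(u')=F'$ by Lemma 1(B), and finiteness gives $F'=F$.

Choose a component $K$ of $R_s$. As $s$ is generic, $K\not\subset R_\tau$. By (3) we can pick points $(s,x)\in K\setminus C_u$ and $(s,y)\in K\cap C_u$. Then $F\notin Y_x$ by Lemma 3. Take a small closed ball $\mathbb B\subset X_\tau$ around $F$ which misses $Y_x$ and has boundary transversal to $Z_\tau(s)$.

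Let $\Delta$ be a small neighbourhood of $s$ in $V$. Over $\Delta\cap V^\circ$, the pairs $(Z_\tau(s'),Z_\tau(s')\cap\mathbb B)$ form a locally trivial family. So the following property of a point $(s',x')\in\pi^{-1}(\Delta\cap V^\circ)$ is locally constant:

$(*)$ the class $[Y_{x'}]$ is orthogonal to all $2m$-cycles in $Z_\tau(s')\cap\mathbb B$.

Consider the connected component of $\pi^{-1}(\Delta)$ containing $K$. It is a complex manifold, so its part over $V^\circ$ is connected. Property $(*)$ holds near $(s,x)$, hence on the whole of this part.

However, there are generic points $(s'',y'',u'')$ of $\Xi_\tau$ arbitrarily close to $(s,y,u)$. Their nodes $F(u'')$ lie inside $\mathbb B$. By 2.2, property $(*)$ fails at some points near $(s'',y'')$. This is a contradiction. ∎

By Lemma 2, every critical point of $\pi$ over $s$ lies in some $C_u$ with $0\ne u\in L$. So Lemma 5 proves (A).

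### 3.3. Hessians

Let $p\in R_s$, and let $t$ be a reduced local equation of $R$ at $p$. Choose analytic coordinates $(a,h_1,\dots,h_j)$ on $V$ centred at $s$, with $\Sigma=\{h_1=\dots=h_j=0\}$. Write $h_i\circ\pi=tg_i$. For $u\in L$ we have
$$f_u=\varphi_u(a)+tg_u.$$
Here $\varphi_u=u|_\Sigma$ has a critical point at $s$. The function $g_u$ lies in the ideal $(g_1,\dots,g_j)$ and can be taken linear in $u$.

Let $u\ne0$ and $g_u(p)=0$, so that $p\in C_u$. Let $H$ be the Hessian of $f_u$ at $p$, and let $\rho$ be the rank of the Hessian $d^2\varphi_u$ at $s$. By Lemmas 5 and 2, a neighbourhood of $p$ in $C_u$ maps into the critical set of $\varphi_u$. That set has dimension at most $N-j-\rho$. By Lemma 3,
$$\operatorname{rk}H=N-\dim C_u\ \ge\ \rho+j-\dim_p(C_u\cap R_s)\ \ge\ \rho+1.\tag{5}$$
If $\operatorname{rk}H=\rho+1$, then $C_u$ contains a component $K$ of $R_s$ through $p$.

Suppose that $R$ is singular at $p$. Since $j\ge2$, there is a non-zero $u\in L$ with $g_u(p)=0$. Then $tg_u$ vanishes to order at least three, so $\operatorname{rk}H\le\rho$. This contradicts (5). Hence $R$ is smooth at $p$.

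Suppose next that all $g_i$ vanish at $p$. The equations $t=g_1=\dots=g_j=0$ describe an algebraic subset of $R$, namely the locus where the ideal of $\Sigma$ fails to generate that of $R$. Apply generic smoothness to its strata. We get a subspace $T\subset T_pI$ which maps isomorphically onto $T_s\Sigma$, and on which $dt$ and all $dg_u$ vanish.

The annihilator of $T$ has dimension $j=\dim L$ and contains $dt\ne0$. So there is a non-zero $u\in L$ with $dg_u=c\,dt$ at $p$ for some $c\in\mathbb C$. Then
$$H=d^2\varphi_u+2c\,dt^2,$$
and the covectors $da,dt$ are linearly independent. By (5), $c\ne0$ and $C_u$ contains a component $K\ni p$ of $R_s$.

The irreducible variety $C_u$ lies in the prime component $R'$ of $R$ through $p$. So $dt$ defines a section of the conormal bundle of $C_u$ twisted by $\mathcal O(R')$. By Lemma 3, the Hessian of $f_u$ has an inverse, which is a quadratic form on this conormal bundle. Evaluating it on $dt$ gives a section of $\mathcal O(2R')|_{C_u}$, with value $1/(2c)$ at $p$. Its restriction to $K$ is non-zero, which contradicts (2). This proves (B).

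### 3.4. Monodromy

By (B) and generic smoothness, $R_s$ is smooth. By (A), each component $K$ of $R_s$ is therefore a connected component of $\pi^{-1}(s)$.

Let $\widetilde\Delta$ be the blow-up along $\Sigma$ of a small ball $\Delta$ around $s$. By (B), the component of $\pi^{-1}(\Delta)$ containing $K$ maps to $\widetilde\Delta$. This map is proper and generically finite, hence surjective. This proves (C).

The exceptional divisor of $\widetilde\Delta$ pulls back to the reduced divisor $R$. So these maps are étale over its generic points. The remaining components of $\pi^{-1}(\Delta)$ are isomorphic to $\Delta$ by (A). Hence a small loop around the exceptional divisor acts trivially on $\Omega$. A small loop around $R$ maps to such a loop, which proves (D). ∎

## §4. The Tower

Number the walls $D_1,\dots,D_n$ so that the dimensions of their faces do not decrease. Let $\mathcal M_k,\Phi_k,\omega_k$ be given by Proposition 1. The next statement is an analogue of Steinberg's theorem on stabilizers in reflection groups.

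**Stabilizer Lemma.** *$\Gamma$ is generated by $\bigcup\mathcal M_k$. The stabilizer $\Gamma_x$ of $x\in\Omega$ is generated by the elements of $\bigcup\mathcal M_k$ that fix $x$.*

*Proof.* The first claim holds because $V$ is simply connected. The variety $I$ is a vector bundle over $X$, so it is also smooth and simply connected. Hence $\Gamma_x$ is generated by the images of loops around the prime divisors in $I\setminus\pi^{-1}(V^\circ)$.

Contracted divisors contribute nothing, by Proposition 2(D). A loop around any other divisor maps to a power of a loop around a hypersurface of $V$. By Proposition 1(A), its monodromy is trivial or lies in some $\mathcal M_k$. ∎

### 4.1. Proof of the First Part of Theorem 1

Let $\Gamma_k$ be the normal subgroup generated by the $\mathcal M_l$ with $l>k$, and put $\Omega_k=\Omega/\Gamma_k$. Then $\Omega_0$ is a point and $\Omega_n=\Omega$. By Proposition 1(D), $\omega_k$ factors through $\Omega_k$. Let $\Omega'_k$ be the image of $\Omega_k$ in $\Omega_{k-1}\times\mathbb R\Phi_k$. We study the two maps
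$$\Omega_k\to\Omega'_k\to\Omega_{k-1}.$$

Fix $x\in\Omega$ and put $B=\Gamma_{k-1}x$. The corresponding fibre of the second map is
$$\omega_k(B)=W(\Phi_k)\,\omega_k(x).$$
Its stabilizer is $\Gamma_{k-1}\Gamma_x$.

For $l<k$, the map $\omega_l$ is constant on $B$. By Proposition 1(B), an element of $\mathcal M_l$ that fixes $x$ therefore fixes all of $B$. For $l\ge k$, the elements of $\mathcal M_l$ act on $\Phi_k$ through $W(\Phi_k)$. By the Stabilizer Lemma, $\Gamma_{k-1}\Gamma_x$ induces the same group as $W(\Phi_k)$ on $\omega_k(B)$ and on its linear span.

This span is the sum of the irreducible components of $\Phi_k$ to which $\omega_k(x)$ has a non-zero projection. So $\Gamma_x$ preserves each of these components. Each of them contains a root $\nu$ with $(\omega_k(x),\nu)=1$, and $\Gamma_x$ is transitive on such roots by Proposition 1(C). Hence there is exactly one component. By Proposition 1(B), $\omega_k(x)$ lies in the orbit of one of its minuscule weights. Thus the group induced on the fibre is minuscule.

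The corresponding fibre of the first map is $B'/\Gamma_k$, where
$$B'=\{y\in B\mid\omega_k(y)=\omega_k(x)\}.$$
For $l\le k$, an element of $\mathcal M_l$ that fixes $x$ fixes all of $B'$. By the Stabilizer Lemma, $\Gamma_k\Gamma_x$ acts trivially on $B'/\Gamma_k$. So the group induced on this fibre is simply transitive. By Lemma 4, all its non-trivial elements are involutions, so it is an elementary abelian 2-group.

A maximal chain of its subgroups factors $\Omega_k\to\Omega'_k$ into equivariant maps of degree two. On their fibres the induced group is $W(A_1)$. ∎

### 4.2. Proof of the Corollary

If $\Gamma$ is primitive, the tower has one step, so $\Gamma$ is minuscule. An orbit that is stable under $-1$ and has more than two points is imprimitive. Removing such orbits leaves the stated list. In a doubly transitive orbit all distances between distinct points are equal. Within the list, this happens only for $S_n$ acting on $n$ points. ∎

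### 4.3. Proof of Theorem 2

By Lemma 4, $\Gamma\subset\widehat\Gamma$, and the two groups have the same orbits on $\Omega\times\Omega$. So $\widehat\Gamma$ preserves every $\Gamma$-invariant equivalence relation, and it acts on all levels of the tower.

It also preserves the function $(\omega_k(x),\omega_k(y))$ and the relation $\omega_k(x)-\omega_k(y)\in\Phi_k$. Every root is such a difference. Therefore $\widehat\Gamma$ acts on $\Phi_k$ by automorphisms, and $\omega_k$ is equivariant for this action.

For each step of the tower, take the elements that act trivially on its target, and consider the group they induce on its source. The order of $\Gamma$, or of $\widehat\Gamma$, is the product of the orders of these groups. For a step of degree two we get a 2-group.

Consider a step $\Omega'_k\to\Omega_{k-1}$. An element acting trivially on $\Omega_{k-1}$ preserves every set $\omega_k(B)$, hence every irreducible component of $\Phi_k$. It acts trivially on $\Omega'_k$ if and only if it acts trivially on $\Phi_k$. The automorphisms of an irreducible root system that preserve a minuscule orbit contain the Weyl group with index at most two.

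The class $\mathcal M_k$ acts trivially on $\Omega_{k-1}$. So for both $\Gamma$ and $\widehat\Gamma$, the group of this step contains $W(\Phi_k)$ with index a power of two. Thus each of $|\Gamma|$ and $|\widehat\Gamma|$ equals $\prod_k|W(\Phi_k)|$ times a power of two. ∎

## §5. Examples

### 5.1. The Converse in Theorem 1

Let $G$ be simple and simply laced, and let $P$ be the maximal parabolic subgroup attached to a minuscule weight. Then $E=T_X$ is irreducible and $V=\mathfrak g$. The pairs consisting of a regular semisimple element and a Borel subalgebra containing it form a connected Galois cover with group $W$. So $\Gamma$ is $W$ acting on $W/W_P$. This realizes every minuscule group. For the quadric of dimension $2n-2$ we get $\Gamma=W(D_n)$ and $\widehat\Gamma=W(B_n)$.

Now take two problems $(X',E')$ and $(X'',E'')$, with groups $\Gamma'$ and $\Gamma''$. Consider the bundle $E'\oplus(\mathcal L\boxtimes E'')$ on $X'\times X''$. Here $\mathcal L$ is an equivariant line bundle on $X'$, so ample that any $|\Omega'|$ points impose independent conditions on its sections.

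The Galois group lies in $\Gamma''\wr\Gamma'$ and surjects onto $\Gamma'$. With the section of $E'$ fixed, the sections of $E''$ over its zeros vary independently. So the group contains $(\Gamma'')^{\Omega'}$ and is the whole wreath product. This completes the proof of Theorem 1. ∎

### 5.2. Quivers and Schubert Problems

Subrepresentations of given dimension in a representation of a quiver are the zeros of a section of $\bigoplus_{i\to j}\mathcal S_i^*\otimes\mathcal Q_j$ on a product of Grassmannians. Here $\mathcal Q_j$ is the tautological quotient. If the quiver has no loops, this bundle is spanned and completely reducible.

A Schubert problem on $\mathrm{Gr}(k,n)$ is a special case, cf. [DSW]. Attach a chain $\mathbb C^1\to\dots\to\mathbb C^n$ to $\mathbb C^n$ for each flag. Along it, prescribe the dimensions of intersection that define the Schubert cell. For generic flags all solutions lie in the open cells, so they correspond bijectively to subrepresentations. The map from representations to tuples of flags has irreducible generic fibres, so the Galois groups agree. Theorems 1 and 2 and the Corollary therefore apply.

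### 5.3. Proof of Theorem 3

By the Corollary, it suffices to prove double transitivity. We count pairs of zeros, as was done for complete intersections in [DM] and [HK].

Sum over the summands of $E$ and put
$$f(i)=\sum_\lambda\dim S_\lambda\mathbb C^i=\sum_{r\ge1}a_r\binom ir,\qquad h(i)=\frac{f(i)}i-i.$$
Here $a_r$ counts the semistandard tableaux of the given shapes whose set of entries is exactly $\{1,\dots,r\}$. A shape $\lambda$ contributes to $a_r$ exactly when $r$ lies between its number of rows and $|\lambda|$. We have $h(1)=a_1-1$ and $h(k)=n-2k$. Moreover,
$$h(i+1)-h(i)=\frac{a_2}2-1+\sum_{r\ge3}\frac{a_r}r\binom{i-1}{r-2}.\tag{6}$$
So $h$ is convex on the positive integers. If $k\ge3$ and $h$ is constant on $[k-2,k]$, then (6) gives $a_3=\dots=a_k=0$ and $a_2=2$. This is exception 2.

Pairs $x,y$ with $\dim(x\cap y)=i$ have codimension $i(n-2k+i)$ in $X\times X$, and $\dim(F_x\cap F_y)=f(i)$. They can occur among the zeros of a generic section only if $f(i)=i(n-2k+i)$. So either $i=0$ and $n\ge2k$, or $i>0$ and $h(i)=h(k)$.

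Suppose that $\Gamma$ is not doubly transitive. By Lemma 4, two values $i<k$ occur. If both are positive, convexity makes $h$ constant on $[k-2,k]$, and we are in exception 2.

Otherwise $h(i)=h(k)\ge0$ for some $1\le i<k$. Convexity gives $h(1)\ge h(k)\ge0$ and $h(2)\le h(1)$. So $a_1\ge1$ and $a_2\le2$. Note that $a_1$ is the number of summands $S^d\mathcal S^*$, and that each of them contributes $d-1$ to $a_2$.

If $a_2=1$, there is exactly one such summand, and it has $d=2$. Then $h(1)=0$, so $n=2k$. This is exception 3.

If $a_2=2$, then $h$ is constant on $[1,k]$. For $k\ge3$ this is exception 2. For $k=2$, every summand contributes to $a_2$. Then $a_1=2$ gives exception 2, while $a_1=1$ gives $n=4$ and exception 1 or 3.

Finally, suppose that $E$ is irreducible or a sum of symmetric powers, and that exception 3 holds. Since $\operatorname{rk}E=k^2$, this forces $E=S^2\mathcal S^*$ and $k=1$, where $\Gamma=S_2$. ∎
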